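\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\half}{\tfrac{1}{2}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Independence of billiard lengths]%
      {Independence of the lengths\\
       of periodic billiard trajectories\\ in an ellipse}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  \setlength{\parskip}{0.4ex plus 0.1ex minus 0.1ex}
  \setlength{\parindent}{0mm}

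  The periodic billiard trajectories in an ellipse form countably many
  Poncelet families. We study the relations among their lengths.

  For transcendental eccentricity, the lengths are linearly independent
  over~$\bar\Q$. For every ellipse other than a circle and every~$n$, only
  finitely many sets of $n$ lengths satisfy a linear relation with nonzero
  rational coefficients. Hence the length spectrum has bounded multiplicity.
  We also treat polynomial relations and several ellipses at once.

  The proofs express the lengths as values of an Eisenstein series of weight
  one. We compare orders of growth where the ellipse degenerates, and we
  count Galois conjugates by the method of Pila and Zannier.
\end{abstract}

\maketitle


\section{Introduction}

Let $\CE$ be an ellipse; throughout the paper, circles are excluded. Apart
from the two axes, every periodic billiard trajectory in~$\CE$ is tangent to
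a confocal ellipse or hyperbola~$C$. By Poncelet's theorem, all trajectories
tangent to~$C$ are then periodic. They have the same least period and the same
length~$L(C)$ over that period. We call $C$ a {\em periodic caustic}. Are the
numbers~$L(C)$ linearly independent over~$\Q$?

The question comes from spectral theory. The singularities of the wave trace
lie at lengths of periodic trajectories~\cite{GMPoisson}, and contributions
of different families can cancel only if their lengths are commensurable.
Independence of all the lengths is the kind of hypothesis under which the
limit distribution of the error term in Weyl's law has been determined for
integrable systems, see~\cite{BKS}. For a generic domain, Petkov and
Stojanov~\cite{PS} showed that the primitive lengths are pairwise
incommensurable. They use local perturbations of the boundary, which are not
available among ellipses. For the circle the answer is negative: its lengths
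$2n \sin(\pi m/n)$ satisfy infinitely many relations with three terms.

Our first result gives a complete answer for all but countably many
eccentricities.

\begin{Theorem} \label{IntroGeneric}
  Suppose that the eccentricity of~$\CE$ is transcendental. Then the lengths
  of the two axes and the numbers~$L(C)$, where $C$ runs through all periodic
  caustics, are linearly independent over~$\bar\Q$.
\end{Theorem}

This does not extend to all ellipses. The ratio of two lengths is a
non-constant continuous function of the eccentricity, so it is rational for
infinitely many algebraic eccentricities. For a given ellipse, however, such
accidents are rare.

\begin{Theorem} \label{IntroAll}
  Let $\CE$ be any ellipse, and let $n, D \ge 1$.
  \begin{enumerate}
    \item There are only finitely many sets $\{C_1, \dots, C_n\}$ of $n$
          periodic caustics such that $\sum c_i\,L(C_i) = 0$ for some
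          $c_1, \dots, c_n \in \Q^\times$.
    \item There is a finite set of periodic caustics outside of which the
          lengths of $n$ distinct periodic caustics never satisfy a nonzero
          polynomial of degree at most~$D$ with rational coefficients.
  \end{enumerate}
\end{Theorem}

The coefficients are not fixed in advance and may be arbitrarily large. This
matters for the length spectrum, which contains all multiples of the~$L(C)$.

\begin{Theorem} \label{IntroMult}
  Let $\CE$ be any ellipse. For all but finitely many periodic caustics~$C$,
  the number $L(C)$ is incommensurable with the length of every periodic
  trajectory not tangent to~$C$. In particular, the number of caustics that
  carry a periodic trajectory of a given length, primitive or not, is bounded
  in terms of~$\CE$.
\end{Theorem}

For comparison, the inverse spectral results of Guillemin and
Melrose~\cite{GMEllipse} and of Hezari and Zelditch~\cite{HZ} rest on the
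trajectories that wind once around the table, whose lengths increase with the
period. Theorem~\ref{IntroMult} covers all winding numbers and both kinds of
caustics. On the other hand, it does not identify the exceptions.

The last application compares two tables. It does not assume that equal
lengths belong to equal periods.

\begin{Theorem} \label{IntroTwo}
  If the sets of numbers~$L(C)$ attached to two ellipses have infinite
  intersection, then the ellipses are congruent.
\end{Theorem}

One question remains open. For algebraic eccentricity, our exceptional set
depends on~$n$, and we do not prove that a single finite set works for
all~$n$. Nor do we make the exceptional sets effective.

The closest earlier work known to us is that of Corvaja and
Zannier~\cite{CZ}. They view the billiard as a section of an elliptic scheme
and prove finiteness theorems for trajectories subject to several closing
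conditions. The length is a further coordinate, which lives on the universal
vector extension of the scheme. Torsion points on a fixed curve in such an
extension were studied by Schmidt~\cite{Schmidt}. Here we have $n$ independent
parameters and an equation that varies with the point. We use the strategy of
Pila and Zannier~\cite{PZ}, as adapted to families by Masser and
Zannier~\cite{MZ}. The main geometric input is Prop.~\ref{PropRigid}, which
determines all isogenies that preserve the billiard section.

Sections \ref{SectNot} and~\ref{SectGeom} set up the elliptic curves.
Theorem~\ref{IntroGeneric} is proved in Section~\ref{SectGeneric}. The other
three theorems are deduced in Section~\ref{SectMain} from a single statement,
whose proof occupies the last two sections.


\section{Notation} \label{SectNot}

After scaling, an ellipse and its confocal conics have the equations
\[ \CE_t : X^2 + \frac{Y^2}{t} = 1 \,, \qquad
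   C_\lambda : \frac{X^2}{1-\lambda} + \frac{Y^2}{t-\lambda} = 1 \,, \]
where $0 < t < 1$. We write $b = \sqrt{t}$; the eccentricity is $\sqrt{1-t}$.
The caustics are the ellipses~$C_\lambda$ with $0 < \lambda < t$ and the
hyperbolas with $t < \lambda < 1$.

Let $T_t = \C \setminus \{0, \pm 1, \pm b\}$. For $\mu \in T_t$, we put
$\lambda = \mu^2$ and $\nu = t/\lambda$, and we consider the elliptic curve
and point
\[ E_\mu : y^2 = R(x) = (1-x)(t-x)(\lambda-x) \,, \qquad P_\mu = (0, b\mu) \,.
\]
The origin~$O$ is the point at infinity. We uniformize $E_\mu$ by
$\C/\Lambda$, with
\[ x = \tfrac{1}{3}(1 + t + \lambda) - \wp(z) \,, \qquad y = \half \wp'(z) \,.
\]
Let $\zeta$ be the Weierstrass zeta function of~$\Lambda$, and let
$\eta : \C \to \C$ be the $\R$-linear extension of the quasi-period map. Then
\[ Z(z) = \zeta(z) - \eta(z) \]
is odd and $\Lambda$-periodic; it is Hecke's Eisenstein series of weight one.
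We write $Z_t(\mu)$ for its value at~$P_\mu$.

Locally on~$T_t$, we choose a basis $\omega_1, \omega_2$ of~$\Lambda$ and a
representative $w \in \C$ of~$P_\mu$, all holomorphic in~$\mu$, and we put
$\eta_j = \eta(\omega_j)$. The {\em Betti coordinates} are the real numbers
$r_1, r_2$ determined by the first of the equations
\begin{equation} \label{EqBetti}
  w = r_1 \omega_1 + r_2 \omega_2 \,, \qquad
  Z_t(\mu) = \zeta(w) - r_1 \eta_1 - r_2 \eta_2 \,.
\end{equation}


\section{Some geometry} \label{SectGeom}

The following formula is classical; compare~\cite{Sieber}.

\begin{Lemma} \label{LemLength}
  A caustic $C_\lambda$ of~$\CE_t$ is periodic if and only if $P_\mu$ is a
  torsion point. If the period is~$m$, then
  $L(C_\lambda) = \pm 2m\,Z_t(\mu)$.
\end{Lemma}
\begin{proof}
  We use elliptic coordinates $u \in [0,t]$ and $v \in [t,1]$, the parameters
  of the two confocal conics through a point of the table. Let $\sigma$ be arc
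  length on a trajectory tangent to~$C_\lambda$, and put
  $dz = d\sigma/(v-u)$. Jacobi's separation of variables (see~\cite{DR}) gives
  \[ (du/dz)^2 = 4R(u) \,, \qquad (dv/dz)^2 = 4R(v) \,. \]
  On each chord, $u$ rises from $0$ to $\min\{t,\lambda\}$ and returns to~$0$.
  A reflection reverses $du/dz$ and preserves $dv/dz$.

  Hence on each chord $u$ is the function~$x$ on a segment $[z_0, z_1]$ whose
  ends represent $P_\mu$ and~$-P_\mu$ in some order. Along the whole
  trajectory, $v$ is the function~$x$ on a horizontal line. After $m$ chords,
  $v$ and~$dv/dz$ have returned to their initial values if and only if
  $\omega = m(z_1 - z_0)$ lies in~$\Lambda$, that is, $2mP_\mu = O$. Since
  elliptic coordinates determine a point up to the finite symmetry group
  of~$\CE_t$, the first claim follows. For the length, we obtain
  \[ \int (v-u)\,dz = \eta(\omega) - m\bigl(\zeta(z_1) - \zeta(z_0)\bigr)
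       = m\bigl(Z(z_0) - Z(z_1)\bigr) = \pm 2m\,Z_t(\mu) \,. \qedhere \]
\end{proof}

\begin{Lemma} \label{LemAlg}
  If $P_\mu$ is torsion, then $Z_t(\mu) \in \Q(b,\mu)$, and
  $Z_t(\sigma\mu) = \sigma Z_t(\mu)$ for every automorphism $\sigma$ of~$\C$
  that fixes~$b$.
\end{Lemma}
\begin{proof}
  Let $f$ be a function with divisor $N(P_\mu) - N(O)$. Then
  \[ \frac{f'(z)}{f(z)} = N\bigl(\zeta(z-w) - \zeta(z) + \eta(w)\bigr)
       = -\frac{N}{z} - N Z_t(\mu) + O(z) \,. \]
  Both $df/f$ and the formal parameter~$z$ at~$O$, given by $dz = -dx/2y$,
  are defined algebraically over~$\Q(b,\mu)$.
\end{proof}

Next we compute the Manin map~\cite{Manin} of our section.

\begin{Lemma} \label{LemManin}
  The operator
  $\CL = \partial_\lambda\,(\lambda-1)(\lambda-t)\,\partial_\lambda + \frac14$
  annihilates $\omega_1$ and~$\omega_2$, and $\CL w = -b/(4\mu^3)$.
  In particular, $w$ is not a constant linear combination of $\omega_1$
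  and~$\omega_2$ on any open set, and $P_\mu$ has a given finite order for
  only finitely many~$\mu$.
\end{Lemma}
\begin{proof}
  Differentiation gives $\CL(dx/y) = \half\,d\bigl(y/(\lambda-x)^2\bigr)$.
  Integrate this over a closed cycle, or from $O$ to~$P_\mu$. In the second
  case, the $x$-coordinates of the end points do not depend on~$\lambda$, and
  $y/(\lambda-x)^2$ vanishes at~$O$. So the section is not torsion, and
  $NP_\mu = O$ is a nontrivial algebraic condition on~$\mu$.
\end{proof}

We say that $\mu_1 \in T_{t_1}$ and $\mu_2 \in T_{t_2}$ are {\em linked} if
\[ (t_2, \nu_2) = (t_1, \nu_1) \qquad\text{or}\qquad
   (t_2, \nu_2) = (1 - t_1,\, 1 - \nu_1) \,. \]

\begin{Proposition} \label{PropRigid}
  Let $\mu_1(s) \in T_{t_1}$ and $\mu_2(s) \in T_{t_2}$ be non-constant
  holomorphic functions on a disc. Suppose that a holomorphic family of
  isogenies $E_{\mu_1} \to E_{\mu_2}$ maps $P_{\mu_1}$ to~$kP_{\mu_2}$, for an
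  integer $k \neq 0$. Then $\mu_1(s)$ and~$\mu_2(s)$ are linked for all~$s$.
\end{Proposition}
\begin{proof}
  We write $\doteq$ for equality up to a nonzero constant factor. Fix~$t$ for
  the moment. Choose the basis of~$\Lambda$ so that $\omega_1/2$
  and~$\omega_2/2$ represent $(1,0)$ and~$(t,0)$, and so that
  $\tau = \omega_2/\omega_1$ lies in the upper half plane. As a function
  of~$\tau$, $\lambda$ is then a coordinate on~$X(2)$, with values
  $1, t, \infty$ at the cusps.

  Up to sign, $(1-t)\omega_1^2$ and $(\lambda-1)\omega_1^2$ are differences of
  values of the $\wp$-function of $\Z + \Z\tau$ at half periods. Therefore
  $\ell_t = \lambda\,\omega_1^2$ is a holomorphic modular form of weight~$2$
  on~$\Gamma(2)$. Such a form has exactly one zero on~$X(2)$. For~$\ell_t$,
  this is the point $\lambda = 0$, which is not a cusp.

  Put $p = (\lambda-1)(\lambda-t)$ and $z = w/\omega_1$. The Wronskian
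  $p\,\omega_1^2\,d\tau/d\lambda$ is constant, so
  \[ \CL w = \omega_1^{-1}\,\partial_\lambda
               \bigl(p\,\omega_1^2\,\partial_\lambda z\bigr)
       \doteq \frac{1}{p\,\omega_1^3}\,\frac{d^2 z}{d\tau^2} \,. \]
  The discriminant form satisfies $\Delta(\tau) \doteq p^2 \omega_1^{12}$.
  Hence Lemma~\ref{LemManin} gives
  \[ \Bigl(\frac{d^2 z}{d\tau^2}\Bigr)^2 \doteq
       \Phi_t(\tau) := \frac{\Delta(\tau)}{\ell_t(\tau)^3} \,. \]
  This is a meromorphic form of weight~$6$. Each of its
  $\SL_2(\Z)$-translates is asymptotic to a nonzero multiple
  of~$e^{2\pi i \tau}$ as $\tau \to i\infty$.

  Now let $\tau_i, z_i$ be these quantities for~$\mu_i(s)$. By assumption,
  $\tau_2 = g\tau_1$ for a constant $g \in \GL_2(\Q)^+$, with lower
  row~$(c,d)$, and
  \[ z_2 = \frac{\kappa\,z_1}{c\tau_1 + d} + \alpha + \beta\tau_2 \]
  with constants $\kappa \neq 0$, $\alpha$, $\beta$. Differentiating twice,
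  we find
  $d^2 z_2/d\tau_2^2 \doteq (c\tau_1+d)^3\,d^2 z_1/d\tau_1^2$.
  So $\Phi_{t_2}|_6\,g \doteq \Phi_{t_1}$ on an open set, hence everywhere.

  Up to a scalar, $g = \gamma\,\mathrm{diag}(m,1)\,\gamma'$ with
  $\gamma, \gamma' \in \SL_2(\Z)$ and $m \ge 1$. Then
  $(\Phi_{t_2}|_6\,\gamma)(m\tau) \doteq (\Phi_{t_1}|_6\,\gamma'^{-1})(\tau)$,
  and the behaviour at~$i\infty$ forces $m = 1$. Thus $g$ induces an
  automorphism of~$X(2)$ that permutes the cusps and takes the zero
  of~$\ell_{t_1}$ to the zero of~$\ell_{t_2}$. In the coordinate~$\nu$, the
  cusps are $0, t, 1$ and the zero is~$\infty$. Hence $\nu_2$ is an affine
  function of~$\nu_1$ that maps $\{0, t_1, 1\}$ onto $\{0, t_2, 1\}$. Such a
  function is real and monotone, so it is $\nu_1$ or~$1 - \nu_1$, and it maps
  $t_1$ to~$t_2$.
\end{proof}


\section{The main result --- transcendental eccentricity} \label{SectGeneric}

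Here we follow each periodic caustic as $t$ varies. Let $\lambda > 0$ with
$\lambda \neq t$, and let $x_1 < x_2 \le x_3$ be the roots of~$R$. Put
$\alpha = x_2/x_1 - 1$ and $\beta = x_3/x_1 - 1$, and define
$\rho \in (0, \half)$ by
\[ 2\rho = \frac{\int_{-\infty}^0 R^{-1/2}\,dx}
                {\int_{-\infty}^{x_1} R^{-1/2}\,dx}
         = \frac{\int_1^\infty \bigl(\xi(\xi+\alpha)(\xi+\beta)\bigr)^{-1/2}d\xi}
                {\int_0^\infty \bigl(\xi(\xi+\alpha)(\xi+\beta)\bigr)^{-1/2}d\xi}
   \,. \]
For $\lambda \neq 1$, the point $\pm P_\mu$ is represented by $\rho$ times the
real period. So it is torsion if and only if $\rho \in \Q$.

\begin{Lemma} \label{LemBranches}
  For every $\rho \in (0,\half)$ and $t \in (0,1)$, there are a unique
  $\lambda_\rho^-(t) \in (0,t)$ and a unique
  $\lambda_\rho^+(t) \in (t,\infty)$ with this value of~$\rho$. Both are real
  analytic in~$t$.
\end{Lemma}
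\begin{proof}
  Normalize the last integrand to a probability measure on~$(0,\infty)$. The
  derivative of~$2\rho$ with respect to~$\alpha$ is the covariance of the
  indicator function of $\xi > 1$ and the increasing function
  $-1/(2\xi + 2\alpha)$, so it is positive. The same holds for~$\beta$.

  On~$(0,t)$, both $\alpha$ and~$\beta$ decrease with~$\lambda$.
  On~$(t,\infty)$, one of them is constant and the other increases. So
  $\partial\rho/\partial\lambda \neq 0$ on both intervals. The integrals show
  that $\rho \to 0$ as $\lambda \to t$, and that $\rho \to \half$ as
  $\lambda \to 0$ or $\lambda \to \infty$. Now apply the implicit function
  theorem.
\end{proof}

Let $\rho$ be rational. Then $\lambda_\rho^\pm$ satisfies a division equation,
so it is algebraic over~$\Q(t)$. The field generated by $\sqrt{t}$ and the
positive square root~$\mu$ of~$\lambda_\rho^\pm$ consists of meromorphic
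functions on~$(0,1)$. Applied over this field, the construction in
Lemma~\ref{LemAlg} gives a function~$Z_\rho^\pm(t)$ that is meromorphic
on~$(0,1)$, algebraic over~$\Q(t)$, and equal to $Z_t(\mu)$ for all but
finitely many~$t$. By Lemma~\ref{LemLength}, $|Z_\rho^-|$ is half the mean
length of a chord. We fix the sign so that $0 < Z_\rho^- \le 1$.

\begin{Lemma} \label{LemAsymp}
  We have
  \begin{align*}
    Z_\rho^-(t) - 1 + 2\rho\sqrt{1-t}
       &\sim -8\rho\,(t/4)^{1/(2\rho)} && \text{as $t \to 0$,} \\
    |Z_\rho^+(t)|
       &\sim (\half - \rho)\,\bigl((1-t)/4\bigr)^{-\rho/(1-2\rho)}
       && \text{as $t \to 1$.}
  \end{align*}
\end{Lemma}
\begin{proof}
  Consider the lattice generated by $2\pi i$ and $2\log h$, where
  $0 < h < 1$. In terms of $U = e^{-z}$, the function $\wp$ differs by a
  constant from
  \[ \CP(U) = \sum_{k \in \Z} \frac{h^{2k} U}{(1 - h^{2k} U)^2} \,. \]
  Put $\varepsilon = h^{2\rho}$ and $\delta = h^{1-2\rho}$, and let $h \to 0$.
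  The point with parameter~$\rho$ is $U = \varepsilon$, and the points of
  order two are $U = h, -h, -1$. So the roots of the corresponding cubic are
  \begin{align*}
    x_{1,2} &= \CP(\varepsilon) - \CP(\pm h)
       = \frac{\varepsilon}{(1-\varepsilon)^2} \mp 2h + O(h\delta) \,, \\
    x_3 &= \CP(\varepsilon) - \CP(-1)
       = \frac{(1+\varepsilon)^2}{4(1-\varepsilon)^2} + O(h\delta) \,.
  \end{align*}
  The value of~$Z$ at this point is
  \[ Z = \frac{1+\varepsilon}{2(1-\varepsilon)} - \rho
         + \sum_{k \ge 1} \Bigl(\frac{h^{2k}\varepsilon}{1 - h^{2k}\varepsilon}
            - \frac{h^{2k}\varepsilon^{-1}}{1 - h^{2k}\varepsilon^{-1}}\Bigr)
       = \sqrt{x_3} - \rho + O(h\delta) \,. \]
  Rescaling the lattice multiplies the roots by a factor and $Z$ by its
  square root.

  First scale so that $(\lambda, t, 1) = (x_1, x_2, x_3)/x_3$. Then
  $t \sim 4\varepsilon$, and $\lambda = \lambda_\rho^-(t)$ by uniqueness.
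  Since $\sqrt{x_3 - x_2} = \half - 2h + O(h\delta)$, we have
  \[ Z - \sqrt{x_3} + 2\rho\sqrt{x_3 - x_2} = -4\rho h + O(h\delta) \,. \]
  Division by $\sqrt{x_3} \to \half$ gives the first claim.

  Next scale so that $(t, 1, \lambda) = (x_1, x_2, x_3)/x_2$. Then
  $1 - t \sim 4\delta$ and $\lambda = \lambda_\rho^+(t)$. The second claim
  follows from $Z/\sqrt{x_2} \sim (\half - \rho)\,\varepsilon^{-1/2}$.
\end{proof}

For example, $\rho = \frac14$ gives the two families of period four. Their
lengths are $4\sqrt{1+t}$ and $4/\sqrt{1-t}$, in agreement with the lemma.

\begin{Theorem} \label{ThmFunctions}
  The functions $1$, $\sqrt{t}$, $\sqrt{1-t}$ and $Z_\rho^\pm(t)$, for
  $\rho \in \Q \cap (0,\half)$, are linearly independent over~$\C$ on every
  open subinterval of~$(0,1)$.
\end{Theorem}
\begin{proof}
  A relation continues analytically to all of~$(0,1)$. As $t \to 1$, the
  functions $Z_\rho^+$ tend to infinity at pairwise different rates, and all
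  the others are bounded. So no $Z_\rho^+$ occurs in the relation. As
  $t \to 0$, the functions
  \[ 1 \,, \qquad \sqrt{t} \,, \qquad 1 - \sqrt{1-t} \,, \qquad
     Z_\rho^-(t) - 1 + 2\rho\sqrt{1-t} \]
  have orders $0$, $\half$, $1$ and $1/(2\rho) > 1$. These orders are
  distinct, so the relation is trivial.
\end{proof}

Theorem~\ref{IntroGeneric} follows. By Lemma~\ref{LemLength}, a nontrivial
relation for~$\CE_{t_0}$ gives a nontrivial $\bar\Q$-linear combination of
these functions that vanishes at~$t_0$. The combination is nonzero and
algebraic over~$\bar\Q(t)$, so its zeros are algebraic numbers.


\section{The main result --- arbitrary eccentricity} \label{SectMain}

Let $F \in \C[X_1, \dots, X_n]$. We call a zero of~$F$ {\em non-degenerate} if
$F$ does not vanish identically on any of the $n$ lines through it that are
parallel to the coordinate axes.

\begin{Theorem} \label{ThmMain}
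  Let $\CE_1, \dots, \CE_n$ be ellipses, not necessarily distinct. Let
  $K \subset \C$ be a finitely generated field, and let $D \ge 1$. There are
  only finitely many tuples $(C_1, \dots, C_n)$, with $C_i$ a periodic caustic
  of~$\CE_i$, such that
  \begin{enumerate}
    \item no two of the pairs $(\CE_i, C_i)$ are similar, and
    \item $(L(C_1), \dots, L(C_n))$ is a non-degenerate zero of some
          polynomial of degree at most~$D$ with coefficients in~$K$.
  \end{enumerate}
\end{Theorem}

We postpone the proof to Section~\ref{SectProof} and first deduce the
remaining statements of the introduction.

For Thm.~\ref{IntroAll}, take all $\CE_i$ equal to~$\CE$. Distinct caustics of
one ellipse never give similar pairs. Every zero of a linear form with nonzero
coefficients is non-degenerate, and this gives the first part. For the second
part, exclude the caustics that occur in the exceptional tuples of length at
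most~$n$. If some of the remaining caustics satisfy a relation, choose one that
involves as few of them as possible. Its zero is non-degenerate. Otherwise, for
some~$i$, all coefficients of the polynomial with respect to~$X_i$ would
vanish there, and one of them would be a relation in fewer variables. This
contradicts the choice of the excluded set.

For Thm.~\ref{IntroMult}, let $K$ contain the lengths of the axes, and use
$D = 1$. The case $n = 2$ compares two caustics, and the case $n = 1$ compares
a caustic with an axis.

For Thm.~\ref{IntroTwo}, apply the theorem to the two ellipses and
$F = X_1 - X_2$. Among the infinitely many solutions of $L(C_1) = L(C_2)$,
there is one with $(\CE_1, C_1)$ similar to $(\CE_2, C_2)$. The ratio of this
similarity is $L(C_2)/L(C_1) = 1$.


\section{The Pila-Zannier machine}

The method needs large Galois orbits, a definable uniformization, and a
statement of functional transcendence. We take these in turn.

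\begin{Lemma} \label{LemGalois}
  Let $K \subset \C$ be a finitely generated field containing $b = \sqrt{t}$.
  There are $c, \theta > 0$ such that $[K(\mu) : K] \ge c\,N^\theta$ whenever
  $\mu \in T_t$ and $P_\mu$ has order~$N$.
\end{Lemma}
\begin{proof}
  By Lemma~\ref{LemManin}, $\mu$ is algebraic over~$\Q(b)$. The algebraic
  closure of~$\Q(b)$ in~$K$ is finite over~$\Q(b)$, and $K$ is regular over
  it. So we may assume $K = \Q(b)$.

  If $b$ is algebraic, we argue as in~\cite{MZ}. The family is not isotrivial
  and the section is not torsion, so $\mu$ has bounded height by Silverman's
  specialization theorem~\cite{Silverman}. On an elliptic curve of bounded
  height, the order of a torsion point is bounded by a polynomial in the
  degree of a field over which curve and point are defined~\cite{David}.

  If $b$ is transcendental, then $\bar\Q(b,\mu)$ is the function field of a
  curve of gonality at most $[K(\mu):K]$, and $(E_\mu, P_\mu)$ defines a map
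  from this curve to~$X_1(N)$. The isomorphism class of $(E_\mu, P_\mu)$
  determines $(1 : t : \lambda)$ up to order, so the map is not constant. By
  Abramovich~\cite{Abramovich}, the gonality of~$X_1(N)$ is at least a
  constant times~$N^2$, and the same then holds for every curve covering it.
\end{proof}

{\em Definable} will mean definable in the o-minimal structure
$\R_{\mathrm{an},\exp}$, see~\cite{DM}.

\begin{Lemma} \label{LemDefinable}
  There is a finite cover of~$T_t$ by simply connected open semialgebraic
  sets, on each of which $Z_t$ and the Betti coordinates are definable. On
  each of them, the map $r = (r_1, r_2)$ is bounded and has fibers of bounded
  finite cardinality.
\end{Lemma}
\begin{proof}
  Use small sectors at the punctures, including~$\infty$, and relatively
  compact discs elsewhere. The functions $\omega_j$, $\eta_j$, $w$, $\zeta(w)$
  solve Gauss-Manin equations, which have regular singularities and
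  quasi-unipotent local monodromy. On a sector, they are therefore polynomials
  in the logarithm of a local parameter~$q$ whose coefficients are convergent
  Puiseux series. So they are definable, and by~\eqref{EqBetti} so are $r$
  and~$Z_t$.

  At $\mu = 0$, the family extends smoothly. At the other punctures, it becomes
  a Tate curve on a finite cover. In a suitable basis, $\tau$ and~$w/\omega_1$
  then have the form $(a/2\pi i) \log q + O(1)$ with $a \in \Q$, and $a > 0$
  in the case of~$\tau$. Their real parts and the ratio of their imaginary
  parts are bounded on the sector, so $r$ is bounded.

  The fibers of~$r$ are discrete by Lemma~\ref{LemManin}. By o-minimality,
  they are finite of bounded size.
\end{proof}

We use the counting theorem in its version for families.

\begin{Theorem}[Pila-Wilkie \cite{PW}] \label{ThmPW}
  Let $(\CX_F)$ be a definable family of subsets of~$\R^m$, and let
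  $\epsilon > 0$. There is a constant~$c$ with the following property. If
  $\CX_F$ contains no semialgebraic arc, then for all $H \ge 1$ it has at most
  $c\,H^\epsilon$ points whose coordinates are rational of height at most~$H$.
\end{Theorem}

We also need the Ax-Schanuel theorem for periods. The following is the case of
an arc in Thm.~1.1 of Bakker and Tsimerman~\cite{BT}; see also~\cite{BCFN}.

\begin{Theorem} \label{ThmAS}
  Let $V$ be an admissible, graded-polarizable variation of integral mixed
  Hodge structure on a smooth complex variety~$S$, with algebraic monodromy
  group~$G$. Consider a non-constant holomorphic map from a disc to~$S$ with
  Zariski dense image. Pull back to the disc the field $\C(S)$ and the entries
  of the period matrix of~$V$ in an algebraic de~Rham basis. The field they
  generate has transcendence degree at least $\dim G + 1$ over~$\C$.
\end{Theorem}

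Together with Prop.~\ref{PropRigid}, this yields what we need.

\begin{Proposition} \label{PropIndep}
  Let $\mu_i(s) \in T_{t_i}$, for $i$ in a finite nonempty set~$I$, be
  non-constant holomorphic functions on a disc, no two of which are linked for
  all~$s$. Suppose that
  $w_i = r_{i1}\,\omega_{i1} + r_{i2}\,\omega_{i2}$, where the $r_{ij}$ are
  algebraic functions of~$s$. Then the functions
  \[ Z_i = \zeta(w_i) - r_{i1}\,\eta_{i1} - r_{i2}\,\eta_{i2} \,,
     \qquad i \in I \,, \]
  are algebraically independent over~$\C$.
\end{Proposition}
\begin{proof}
  We may pass to a smaller disc at any time. Let $S$ be the smooth locus of
  the Zariski closure of the image of~$(\mu_i)$ in $\prod T_{t_i}$, and let
  $M$ be an algebraic closure of~$\C(S)$. Over~$M$, we have non-isotrivial
  elliptic curves~$E_i$ with points~$P_i$ of infinite order. Suppose that the
  $E_i$ fall into $k$ isogeny classes. The $\mu_i$ within one class are
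  algebraic over each other, so $\dim S \le k$.

  In each class, transport the points to a single curve by isogenies and
  choose a maximal $\Z$-independent subset. Let $I_0 \subset I$ be the set of
  all chosen indices, and let $m = \#I_0$. Then $m \ge k$.

  Take $V = \bigoplus_i H_1(E_i, \{O, P_i\})$. On $\bigoplus_i H_1(E_i)$, the
  connected algebraic monodromy group is~$\SL_2^k$. This follows from
  Goursat's lemma, because non-isotrivial elliptic schemes with isomorphic
  rational local systems are isogenous (\cite{Deligne}, \S\,4.4). By Andr\'e's
  theorem (\cite{Andre}, Thm.~3), the integrals of the first and second kind
  attached to independent sections are algebraically independent over the
  field of periods. So the unipotent radical of~$G$ has dimension~$2m$, and
  $\dim G = 3k + 2m$.

  By the isogeny and addition formulas, all entries of the period matrix are
  algebraic over the field generated by~$\C(S)$, the periods and quasi-periods
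  of one curve in each class, and the $w_i$ and~$\zeta(w_i)$ with $i \in I_0$.
  By Legendre's relation, the periods and quasi-periods contribute at
  most~$3k$ to the transcendence degree. Once we adjoin~$s$, our hypothesis
  allows us to omit the~$w_i$ and to replace $\zeta(w_i)$ by~$Z_i$. Therefore
  Thm.~\ref{ThmAS} gives
  \[ 3k + 2m + 1 \le \dim S + 3k + 1 + \trdeg_\C \C(Z_i : i \in I_0)
                 \le 4k + m + 1 \,. \]
  Since $m \ge k$, equality holds throughout. So $m = k$, and the $Z_i$ with
  $i \in I_0$ are algebraically independent.

  Finally, $m = k$ says that any two points in the same class are dependent.
  If some class contained two indices, the corresponding functions~$\mu_i$
  would be linked for all~$s$, by Prop.~\ref{PropRigid}. Hence $I_0 = I$.
\end{proof}


\section{Proof of the main result} \label{SectProof}

We now prove Thm.~\ref{ThmMain}. Enlarge $K$ so that it contains the semi-axes
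of all the~$\CE_i$. Multiplying the variables by elements of~$K^\times$
affects neither the degree of a polynomial nor the non-degeneracy of a zero.
So we may assume that $\CE_i = \CE_{t_i}$. By Lemma~\ref{LemLength}, a tuple
as in the theorem then gives points $\mu_i \in T_{t_i}$ and a polynomial
$F \in K[X_1, \dots, X_n]$ of degree at most~$D$, such that each $P_{\mu_i}$
is torsion and
\begin{enumerate}
  \item[(a)] no two of the $\mu_i$ are linked;
  \item[(b)] $(Z_{t_1}(\mu_1), \dots, Z_{t_n}(\mu_n))$ is a non-degenerate
             zero of~$F$.
\end{enumerate}
To check~(a), note that $(t_i, \nu_i) = (t_j, \nu_j)$ would make the two pairs
similar. The other kind of link is impossible as well. A real caustic has
$0 < \lambda < 1$ and hence $\nu > t$, so $t_i + t_j = 1$ implies
$\nu_i + \nu_j > 1$.

Let $N$ be the largest of the orders of the~$P_{\mu_i}$. By
Lemma~\ref{LemManin}, it suffices to bound~$N$ in terms of $K$, $D$ and
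the~$t_i$.

For any complex polynomial~$F$ of degree at most~$D$, let
$\CX_F \subset \R^{2n}$ be the set of Betti coordinates, in the charts of
Lemma~\ref{LemDefinable}, of all tuples in $\prod T_{t_i}$ that satisfy (a)
and~(b). No torsion condition is imposed here. The sets $\CX_F$ form a
definable family, with the coefficients of~$F$ as parameters.

Let $\sigma$ be an automorphism of~$\C$ that fixes~$K$. By Lemma~\ref{LemAlg},
the tuple $(\sigma\mu_i)$ again satisfies (a) and~(b), with the same~$F$, and
the orders of the points are unchanged. By Lemma~\ref{LemGalois}, there are
$\gg N^\theta$ such tuples. By Lemma~\ref{LemDefinable}, they give
$\gg N^\theta$ distinct rational points of~$\CX_F$ whose coordinates have
height $\ll N$. None of the implied constants depends on~$F$. If $N$ is large
enough, Thm.~\ref{ThmPW} with $\epsilon = \theta/2$ therefore shows that
$\CX_F$ contains a semialgebraic arc.

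It remains to see that no $\CX_F$ contains such an arc. Suppose that one does,
and parametrize a piece of it by real analytic algebraic
functions~$r_{ij}(s)$, not all constant. By definable choice and analytic cell
decomposition, we can lift a smaller piece to real analytic
functions~$\mu_i(s)$, each lying in one chart, that have these Betti
coordinates and satisfy (a) and~(b). The set $I$ of indices for which $\mu_i$
is not constant is nonempty.

Extend the functions $\mu_i$ and~$r_{ij}$ holomorphically to a disc. The first
identity in~\eqref{EqBetti} persists, and the second shows that
$s \mapsto Z_{t_i}(\mu_i(s))$ extends to the function~$Z_i$ of
Prop.~\ref{PropIndep}. By~(a), that proposition applies, so the $Z_i$ with
$i \in I$ are algebraically independent. The other $Z_i$ are constant, and
$F(Z_1, \dots, Z_n) = 0$. Hence $F$ becomes the zero polynomial when these
constants are substituted for the $X_i$ with $i \notin I$. This contradicts
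the non-degeneracy in~(b), and Thm.~\ref{ThmMain} is proved.


\end{document}
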